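\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\def\CX{{\mathbb C}}\def\QX{{\mathbb Q}}\def\ZX{{\mathbb Z}}
\def\calP{{\cal P}}\def\calD{{\cal D}}\def\calU{{\cal U}}\def\calO{{\cal O}}
\def\calA{{\cal A}}\def\calB{{\cal B}}\def\calH{{\cal H}}
\def\Aut{{\rm Aut}}\def\acl{{\rm acl}}\def\tp{{\rm tp}}\def\GL{{\rm GL}}\def\Sing{{\rm Sing}}
\def\der{\partial}\def\sd{\sigma\der}\def\pp{{\mathfrak p}}
\title{Differential Transcendence for Nonlinear Difference Equations with Arbitrary Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Puiseux series at infinity that satisfy an algebraic difference equation, of any order and degree, whose coefficients are arbitrary series. We show that such a series either satisfies no polynomial differential equation or can be obtained from the coefficients and their shifts by algebraic operations, linear differential equations and abelian functions. If the coefficients are holonomic, the series is either hypertranscendental or an algebraic function of holonomic series.
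\end{abstract}

\tableofcontents

\section{Introduction}

H\"older's theorem \cite{hoelder} says that the recurrence $\Gamma(x+1)=x\Gamma(x)$ prevents $\Gamma$ from satisfying a polynomial differential equation. Hardouin and Singer \cite{HS} explained this by a Galois theory which applies to linear difference equations over any field with commuting operators $\sigma$ and $\der$. For linear equations over $\CX(x)$ the picture was completed by Sch\"afke and Singer \cite{SS}, Arreche and Singer \cite{AS}, and Adamczewski, Dreyfus and Hardouin \cite{ADH}. In particular, it is shown in \cite{ADH} that a Laurent series in $1/x$ satisfying such an equation is rational or hypertranscendental. Elliptic coefficients are treated in \cite{dSHR}. For nonlinear equations, the published results known to us concern special families, beginning with the Riccati equations of Tietze \cite{tietze} and the Poincar\'e equations of Ritt \cite{ritt}.

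In this paper we remove, for the shift and for series at infinity, both the assumption of linearity and all assumptions on the coefficients. Section~\ref{prelim} contains the definitions and tools. In Section~\ref{relations} we prove the following ({\em cf.} Theorem~\ref{main}).

\begin{quotation}\noindent{\em Let $F\supset\CX(x)$ be any field of Puiseux series in $1/x$ that is stable under $x\mapsto x\pm1$ and $\frac{d}{dx}$. Let $y$ be a Puiseux series such that
\[P(y(x),y(x+1),\ldots,y(x+m))=0\]
for some nonzero polynomial $P$ over $F$. Then either $y$ satisfies no polynomial differential equation over $\CX(x)$, or $y$ lies in a tower of algebraic and strongly normal extensions of $F$.}\end{quotation}

Thus, although neither equation is assumed to be linear, every exception to H\"older's principle is accounted for by Kolchin's differential Galois theory. Exceptions that are transcendental over $F$ do occur (Example~\ref{sharp}). Call a series {\em holonomic} if it satisfies a homogeneous linear differential equation over $\CX(x)$. For such coefficients we determine the exceptions exactly ({\em cf.} Theorem~\ref{holo}).

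\begin{quotation}\noindent{\em A Puiseux series that satisfies an algebraic difference equation with holonomic coefficients is either hypertranscendental or algebraic over the field generated by the holonomic series.}\end{quotation}

The second alternative can often be ruled out by looking at singular points. For instance ({\em cf.} Corollary~\ref{crit}),

\begin{quotation}\noindent{\em For every rational function $R$, all Puiseux series solutions of
\[y(x+1)+y(x-1)=R(x,y(x))+e^{1/x}\]
are hypertranscendental.}\end{quotation}

The main idea is one of descent. The differential equation of $y$ over $F$ has invariants which possess a smallest field of definition, of finite transcendence degree. The difference equation forces this field to be stable under a power of the shift, and we show that such a field is algebraic over $\CX(x)$. The trichotomy theorem for differentially closed fields then leaves only the Galois case. The model theory of this situation, without analytic hypotheses, has been studied by Li and Scanlon \cite{LS}. Descent arguments of a related kind appear in the work of Chatzidakis and Hrushovski \cite{CH1}. Our theorems can also be read as describing difference relations among solutions of differential equations, a subject developed for linear equations in \cite{DHW}.

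The Appendix supplies the statement about fields of finite transcendence degree. As in \cite{SS}, we compare the two equations at infinity. The nonlinear case requires arithmetic as well: we eliminate the Stokes phenomenon by using the Hermite--Lindemann theorem and reduction modulo large primes.

Our results concern formal series, and so also functions having such a series as asymptotic expansion in a sector. We do not treat arbitrary meromorphic solutions, nor $q$-difference or Mahler equations.

\section{Differential Fields of Series}\label{prelim}

Let $\calP=\bigcup_N\CX((x^{-1/N}))$, an algebraically closed field. Let $\der=\frac{d}{dx}$ and let $\sigma=\exp(\der)$ be the shift $x\mapsto x+1$. We write $k\subset\calP$ for the algebraic closure of $\CX(x)$.

\begin{defin} A {\em $\sd$-field} is a field $\CX(x)\subset F\subset\calP$ with $\sigma F=F$ and $\der F\subset F$. A series $y$ is {\em $\sigma$-algebraic over $F$} if $y,\sigma y,\sigma^2y,\ldots$ are algebraically dependent over $F$. It is {\em differentially algebraic} if $y,\der y,\der^2y,\ldots$ are algebraically dependent over $\CX(x)$, and {\em hypertranscendental} otherwise.\end{defin}

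The differentially algebraic series form an algebraically closed $\sd$-field $\calD$. We fix a differential closure $\hat\calP$ of $\calP$. Its field of constants is $\CX$.

\begin{defin} A series $y$ is {\em classical over $F$} if there are differential fields $F=L_0\subset\cdots\subset L_s\subset\hat\calP$ with $y\in L_s$, such that each $L_{i+1}$ is an algebraic or a strongly normal extension of $L_i$.\end{defin}

Equivalently, $y$ is obtained from $F$ by algebraic operations, solving linear differential equations and substituting primitives into abelian functions (\cite{kolchin}, Ch.~VI; \cite{umemura}). The next result is proved in the Appendix.

\begin{prop}\label{base} (Section~\ref{stokes}) If $y\in\calD$ is $\sigma$-algebraic over $\CX(x)$, then $y\in k$.\end{prop}

We shall use the model theory of differential fields. Let $\calU\supset\hat\calP$ be a differentially closed field that is sufficiently saturated and homogeneous, and extend $\sigma$ to a differential automorphism of $\calU$. We write $\Aut(\calU/A)$ for the group of differential automorphisms fixing $A$ pointwise, and $\acl(A)$ for the algebraic closure of the differential field generated by $A$. A {\em closed field} is a small subfield $A=\acl(A)$ containing $k$. Independence means algebraic disjointness of the differential fields generated. Types over closed fields are stationary. The canonical base of such a type lies in the differential field generated by finitely many of its realizations. All types below have finite transcendence degree, and {\em internal} means internal to the constants of $\calU$. We need four standard facts, in which $A$ is a closed field.

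\begin{enumerate}
\item[(F1)] A nonalgebraic type $\tp(a/A)$ is nonorthogonal to some minimal type. Let $p$ be any such minimal type. If $p$ is nonorthogonal to the constants, there is $b\in\acl(Aa)\setminus A$ with $\tp(b/A)$ internal. If $p$ is locally modular, there is a tuple $b$ in $\acl(Aa)$ with $\tp(b/A)$ minimal and nonorthogonal to $p$ (\cite{pillay}, Ch.~2 and 7; see also \cite{MP}, \S2).
\item[(F2)] (Hrushovski and Sokolovi\'c; see \cite{NP}, \S2.) A minimal type orthogonal to the constants is locally modular. It is either trivial or nonorthogonal to the Manin kernel of a simple abelian variety that does not descend to the constants. Two such Manin kernels are nonorthogonal if and only if the abelian varieties are isogenous.
\item[(F3)] Let $p=\tp(a/A)$ be minimal and trivial. If $B_1,\ldots,B_s$ are independent over $A$ and $a\in\acl(AB_1\ldots B_s)$, then $a\in\acl(AB_i)$ for some $i$ (\cite{BH}, Lemma 1.4). A minimal type over $A$ that is nonorthogonal to $p$ is trivial and has a realization interalgebraic with $a$ over $A$.
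\item[(F4)] If $\tp(a/A)$ is almost internal, then $a$ is interalgebraic over $A$ with a tuple $b$ such that $\tp(b/A)$ is internal \cite{JJP}. If $A$ and $b$ lie in $\hat\calP$, the realizations of $\tp(b/A)$ in $\hat\calP$ generate a strongly normal extension of $A$. Its Galois group is connected and permutes these realizations transitively \cite{pillay2}.
\end{enumerate}

\section{Differential Relations for Solutions of Nonlinear Difference Equations}\label{relations}

We first prove a descent lemma. We then apply it twice, once to a class of minimal types and once to a subfield of $\calU$.

\subsection{Descent.} The first half of the next proof is a known argument about groups generated by stabilizers; compare \cite{lascar}.

\begin{lem}\label{descent} Let $\Omega$ be an element of a set on which $\Aut(\calU)$ acts. Assume that $\Omega$ is fixed by $\sigma^r$ for some $r\geq1$, and by $\Aut(\calU/A)$ for some closed field $A\subset\calP$ of finite transcendence degree over $k$. Then $\Omega$ is fixed by $\Aut(\calU/k)$.\end{lem}

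\begin{proof} Choose $A$ of least transcendence degree and let $B=\sigma^rA$. The group $G$ generated by $\Aut(\calU/A)$ and $\Aut(\calU/B)$ fixes $\Omega$.

Let $b$ be a small tuple generating a differential field of finite transcendence degree over $k$. Choose $b_1$ in its $G$-orbit so that the transcendence degree of $\acl(ABb_1)$ over $AB$ is maximal. Some $\Aut(\calU/A)$-conjugate of $b_1$ is independent from $B$ over $A$. By maximality, so is $b_1$. In the same way $b_1$ is independent from $A$ over $B$. The canonical base of $\tp(b_1/\acl(AB))$ therefore lies in $A\cap B$, and $b_1$ is independent from $AB$ over $A\cap B$.

Now let $a$ enumerate $A$ and let $h\in\Aut(\calU/A\cap B)$. Apply the preceding paragraph to $a$ and to $h(a)$. The resulting tuples have the same type over $A\cap B$, hence over $AB$ by stationarity. So $h(a)=g(a)$ for some $g\in G$. Since $g^{-1}h\in\Aut(\calU/A)$, we have $h\in G$.

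Thus $\Aut(\calU/A\cap B)$ fixes $\Omega$. By minimality $A\subset B$, and so $A=\sigma^rA$. Every element of $A$ is now differentially algebraic and $\sigma$-algebraic over $\CX(x)$. Proposition~\ref{base} gives $A=k$.\end{proof}

\subsection{Arbitrary coefficients.} The following lemma will dispose of Manin kernels.

\begin{lem}\label{abelian} Let $X$ be an abelian variety over $k$. If $\sigma^r(X)$ is isogenous to $X$ for some $r\geq1$, then $X$ descends to $\CX$.\end{lem}

\begin{proof} Spread $X$ out to a polarized abelian scheme over a smooth connected hyperbolic curve $S$, on which $x$ is a finite covering of degree $e$ of a Zariski open subset of $\CX$. Let $\omega\geq0$ be the curvature form of the determinant of the Hodge bundle with its $L^2$ metric. Up to a constant factor, $\omega$ is the pullback of the invariant K\"ahler form of Siegel space by the period map. It has finite integral by the Schwarz lemma, and it vanishes only if the family is isotrivial.

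The finite measure $e^{-1}x_*\omega$ on $\CX$ does not depend on $S$. It is unchanged by isogenies, since these multiply the metric by a constant. Replacing $X$ by $\sigma^r(X)$ translates this measure by $-r$. A finite measure invariant under a nonzero translation is zero.\end{proof}

\begin{prop}\label{internal} Let $F\subsetneq E\subset\calD$ be algebraically closed $\sd$-fields, with $E$ of finite transcendence degree over $F$. Then $\tp(b/F)$ is internal for some $b\in E\setminus F$.\end{prop}

\begin{proof} Assume not. By (F1) and (F2) there is a tuple $a$ in $E$ such that $p=\tp(a/F)$ is minimal and locally modular. The tuples $\sigma^ia$ all lie in $E$, so they are dependent over $F$. Hence two of the types $\sigma^ip$ are nonorthogonal, and the nonorthogonality class $\Omega$ of $p$ is fixed by some $\sigma^r$, $r\geq 1$. Since $F\subset\calD$, the type $p$ is based on a closed field $A\subset F$ of finite transcendence degree over $k$. By Lemma~\ref{descent}, $\Omega$ is fixed by $\Aut(\calU/k)$.

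Suppose that $p$ is not trivial, and let $X$ be the abelian variety given by (F2). Its isogeny class is fixed by $\Aut(\calU/k)$ and by $\sigma^r$. This class contains only countably many polarized abelian varieties up to isomorphism. The moduli point of a polarization of $X$ therefore has a countable orbit under $\Aut(\calU/k)$, and so is defined over $k$. Thus $X$ descends to $k$, and by Lemma~\ref{abelian} to $\CX$. This contradicts (F2).

Suppose now that $p$ is trivial. We first replace it by a type over $k$. Choose $g\in\Aut(\calU/k)$ such that $A_1=gA$ is independent from $A$ over $k$. The types $p|A$ and $g(p|A)$ are nonorthogonal. By (F3), their nonforking extensions to $\acl(AA_1)$ have realizations $a_0$ and $a_1$ that are interalgebraic over this field. The tuple $a_1A_1$ is independent from $A$ over $k$ and dependent on $a_0$ over $A$. So $\tp(a_1A_1/k)$ is nonorthogonal to $p$. By (F1), some minimal type over $k$ is nonorthogonal to $p$. Applying (F3) over $F$, we find a tuple $b$ in $\acl(Fa)\subset E$, independent from $F$ over $k$, such that $\tp(b/k)$ is minimal and trivial.

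Let $j$ be least such that $b,\sigma b,\ldots,\sigma^jb$ are dependent over $F$. Then $F,b,\ldots,\sigma^{j-1}b$ are independent over $k$, and $\sigma^jb$ is algebraic over the differential field they generate. It does not lie in $F$. By (F3), $\sigma^jb\in\acl(k\,\sigma^ib)$ for some $i<j$. Therefore $\acl(kb)$ is stable under $\sigma^{j-i}$. Proposition~\ref{base} shows that $b$ lies in $k$, a contradiction.\end{proof}

\begin{thm}\label{main} Let $F$ be any $\sd$-field and let $y\in\calP$ be $\sigma$-algebraic over $F$. Then $y$ is either hypertranscendental or classical over $F$.\end{thm}

\begin{proof} We may assume that $y\in\calD$ and that $F$ is algebraically closed. Let $a=(y,\ldots,\sigma^my)$ be algebraically dependent over $F$. Every realization of $\tp(a/F)$ is differentially algebraic over $\CX(x)$, so the canonical base of this type lies in $F_0=F\cap\calD$. Hence $a$ is independent from $F$ over $F_0$, and $y$ is $\sigma$-algebraic over $F_0$.

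A relation of least order over $F_0$ involves both its first and its last variable. It follows that all $\sigma^iy$, $i\in\ZX$, are algebraic over $F_0(a)$. So $E=\acl(F_0a)\subset\calD$ is a $\sd$-field of finite transcendence degree over $F_0$.

Let $F_{i+1}$ be the set of elements of $E$ whose type over $F_i$ is almost internal. These are algebraically closed $\sd$-fields. By Proposition~\ref{internal} they increase strictly until they reach $E$. By (F4), $F_{i+1}=\acl(F_ib_i)$ with $\tp(b_i/F_i)$ internal. If $L\subset\hat\calP$ is a closed field containing $F_i$, then $\tp(b_i/L)$ is again internal. By (F4), $F_{i+1}$ lies in the algebraic closure of a strongly normal extension of $L$. Starting with $L=F$, we obtain the required tower.\end{proof}

\begin{cor} A series satisfying an algebraic difference equation whose coefficients are classical over $\CX(x)$ is either classical over $\CX(x)$ or hypertranscendental.\end{cor}

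\begin{proof} The series that are classical over $\CX(x)$ form a $\sd$-field $F$. A tower over $F$ containing $y$ can be described using finitely many elements of $F$.\end{proof}

\begin{ex}\label{sharp} One cannot replace ``classical'' by ``algebraic'' in Theorem~\ref{main}. Let $y=e^{1/x}$ and let $F$ be generated over $\CX(x)$ by the quotients $\sigma^{i+1}y/\sigma^iy$, $i\in\ZX$. This is a $\sd$-field over which $y$ is $\sigma$-algebraic. The $\sigma^iy$ are algebraically independent over $\CX(x)$ by the Kolchin--Ostrowski theorem, so $y$ is transcendental over $F$.\end{ex}

\subsection{Holonomic coefficients.} Let $H\subset\calD$ be the algebraic closure of the field generated by the holonomic series. It is a $\sd$-field. Each of its elements satisfies a difference equation of order zero over $H$, so the following result is best possible.

\begin{thm}\label{holo} If $y\in\calP$ is $\sigma$-algebraic over $H$, then either $y\in H$ or $y$ is hypertranscendental.\end{thm}

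\begin{proof} Assume $y\in\calD$. As above, there is a tuple $a=(y,\ldots,\sigma^my)$ such that $E=\acl(Ha)$ is a $\sd$-field of finite transcendence degree over $H$. Let $\calH$ be the field generated by all solutions in $\calU$ of homogeneous linear differential equations over $\CX(x)$. The field $\Omega=\acl(\calH a)=\acl(\calH E)$ is mapped onto itself by $\sigma$ and by $\Aut(\calU/\acl(ka))$. By Lemma~\ref{descent}, it is mapped onto itself by $\Aut(\calU/k)$.

Let $a'$ realize $\tp(a/k)$ independently from $a$. Then $a'$ lies in $\Omega$, so $a'\in\acl(kah)$, where $h$ is a tuple of solutions of a single linear equation. Choose a fundamental system $h_0$ of this equation that is independent from $aa'$ over $k$. The entries of $h$ are combinations of those of $h_0$ with constant coefficients, and $a'$ is independent from $ah_0$ over $k$. Thus $\tp(a/k)$ is almost internal. By (F4), $a$ is interalgebraic over $k$ with a tuple $b$ in $E$ whose conjugates generate a strongly normal extension $L\subset\hat\calP$ of $k$.

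We claim that the Galois group $G$ of $L$ is linear. The stabilizer $S$ of $b$ meets the center of $G$ trivially, because $G$ acts faithfully and transitively on the conjugates of $b$. The quotient of a connected algebraic group by its center is linear, so $S$ is linear. Let $G_0$ be the largest connected linear subgroup of $G$. By Chevalley's theorem, $G/SG_0$ is an abelian variety. It is the Galois group of the fixed field $L_0$ of $SG_0$, and $L_0\subset k\langle b\rangle\subset E$.

Let $W\subset E$ be the compositum of the fields $\sigma^iL_0$, $i\in\ZX$. The compositum of finitely many of them is strongly normal over $k$, with an abelian variety as Galois group. An abelian variety and a connected linear group have no nontrivial common quotient. Hence $W$ is algebraically disjoint from every Picard-Vessiot extension of $k$ in $\hat\calP$, and so from $H$. Therefore $W$ has finite transcendence degree over $k$. Since $\sigma W=W$, Proposition~\ref{base} gives $W=k$. So $G=SG_0$, which proves the claim.

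It follows that $L$ is a Picard-Vessiot extension of $k$. By uniqueness of such extensions over $\calP$, we may identify $L\calP$ with the field generated over $\calP$ by the formal solutions at infinity of a linear equation over $k$. These are sums of terms $fx^\alpha(\log x)^je^Q$, with $f\in\calP$ holonomic and $Q$ a polynomial in a root of $x$ (\cite{PS}, Ch.~3). Thus $b$ is rational over $H$ in finitely many elements $x^\alpha,\log x,e^Q$, which can be chosen algebraically independent over $\calP$. As $b$ lies in $\calP$, it lies in $H$. Hence $y\in H$.\end{proof}

To apply this theorem we attach singular points to the elements of $H$. For $\alpha\in\CX$, let $H_\alpha$ be the closed field generated by the series that are annihilated by an operator in $\CX(x)[\der]$ nonsingular at $\alpha$. For $g\in H$ let $\Sing(g)=\{\alpha\mid g\notin H_\alpha\}$. This set is finite, and $\Sing(\sigma g)=\Sing(g)-1$. If $g\in H_\alpha$, then uniqueness of Picard-Vessiot extensions shows that $\CX(x)\langle g\rangle$ embeds over $\CX(x)$ in the differential field of Puiseux series in $x-\alpha$. For example, $\Sing(e^{1/x})=\{0\}$ and $\Sing(\arctan(1/x))=\{\pm i\}$.

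\begin{cor}\label{crit} Let $m\geq1$ and let $R$, $S$ be rational functions, with $R$ depending on its second variable. Let $g\in H$ be such that $\Sing(g)$ meets some coset of $\ZX$ in exactly one point. Then every solution $y\in\calP$ of
\[\sigma^my=R(x,y)+S(x,\sigma y,\ldots,\sigma^{m-1}y)+g\]
is hypertranscendental.\end{cor}

\begin{proof} Let $\alpha$ be the point in question. If $y\in\calD$, then $y\in H$ by Theorem~\ref{holo}. Since $g\notin H_\alpha$, the set $\Sing(y)\cap(\alpha+\ZX)$ is not empty. Let $\alpha+i$ and $\alpha+j$, $i\leq j$, be its extreme elements. The series $y$ is algebraic over $\CX(x,g,\sigma y,\ldots,\sigma^my)$. So $\alpha+j\in\Sing(g)$, and $j=0$. Likewise $\sigma^my\in\CX(x,g,y,\ldots,\sigma^{m-1}y)$ gives $i-m=0$. This contradicts $i\leq j$.\end{proof}

\begin{ex} Each of the equations
\[y(x+1)=y(x)^2+e^{1/x}-1,\qquad y(x+1)+y(x-1)=y(x)^2+\arctan(1/x)\]
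has a unique solution in $x^{-1}\CX[[x^{-1}]]$, found by successive approximation. Both solutions are hypertranscendental. A differential equation for a holomorphic function passes to its asymptotic expansion, so any function asymptotic to one of these series in a sector is hypertranscendental as well.\end{ex}

\section{Appendix}

This appendix proves Proposition~\ref{base}. Section~\ref{conv} treats convergent series. Sections~\ref{tame} and~\ref{deform} contain the arithmetic preparation, and Section~\ref{stokes} proves convergence.

\subsection{Convergent Solutions}\label{conv}

The degree count in the next proof is modeled on the theory of distant degree in \cite{CH2}.

\begin{lem}\label{convergent} A convergent series $y\in\calP$ that is $\sigma$-algebraic over $\CX(x)$ lies in $k$.\end{lem}

\begin{proof} Let $y_i=\sigma^iy$. For a finite set $I\subset\ZX$ let $L_I=\CX(x)(y_i\mid i\notin I)$ and $d_I=[L_\emptyset:L_I]$. These degrees are finite, since each $y_i$ is algebraic over $\CX(x)(y_j\mid j>i)$. If $I$ and $J$ are disjoint, then $[L_J:L_{I\cup J}]\geq d_I$, so $d_{I\cup J}\geq d_Id_J$.

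Write $D(l)$ for $d_I$ when $I$ consists of $l$ consecutive integers. The ratio $D(l+1)/D(l)$ is the degree of $y_0$ over $L_{[-l,0]}$. It is nondecreasing and bounded, so $D(l)=C\mu^l$ for large $l$. The degree of $y_0$ over $L_{[-l,l]}$ is then
\[D(2l+1)/d_{[-l,-1]\cup[1,l]}\ \leq\ D(2l+1)/D(l)^2\ =\ \mu/C .\]

Suppose $y$ converges for $|x|>r$. We regard convergent series as functions on a half-plane ${\rm Im}\,x\gg0$. The elements of $L_{[-l,l]}$ extend meromorphically to the strip $|{\rm Re}\,x|<l-r$. So $y$ has degree at most $\mu/C$ over the field of meromorphic functions on each such strip. Its monic minimal polynomial is therefore independent of $l$ for large $l$, and has coefficients meromorphic on $\CX$.

This polynomial divides the minimal polynomial of $y$ over $L_{[-l,l]}$, whose roots are convergent Puiseux series. Hence its coefficients are convergent Puiseux series at infinity. Being meromorphic on $\CX$, they are rational.\end{proof}

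\subsection{Denominators}\label{tame}

Fix $N\geq1$, let $t=x^{-1/N}$, and let $u$ be a finite, possibly empty, tuple of variables. In what follows $R$ denotes a finitely generated subring of $\CX$, which we enlarge when needed.

\begin{defin} An element of $\CX[[t,u]][1/t]$ is {\em tame} if there are a ring $R$ and a constant $C$ such that, for all $j\geq1$, the coefficients of the monomials $t^iu^\beta$ with $i<Nj-C$ lie in $R[1/(j-1)!]$.\end{defin}

The tame elements form a $\CX[t,1/t]$-algebra containing every $R[[t,u]]$. It is stable under partial derivatives and under substitution of tame series divisible by $t$ for the variables $u$. The inverse of a nonzero tame element of $\CX((t))$ is tame. If the $g_i$ are power series that are tame with the same $R$ and $C$, then $\sum_it^{Ni}g_i/i!$ is tame. By contrast, in $\exp(t^b)$ with $0<b<N$ the denominator $p$ appears too early. The next lemma exploits this, in the spirit of the $p$-curvature arguments of \cite{katz}.

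\begin{lem}\label{exps} Let $0<b<N$ and $\gamma\in\CX^*$. For $i$ in a finite set, let $g_i\in\CX((t))$ be tame and let $\psi_i=n_i\gamma t^b+O(t^{b+1})\in R[[t]]$, with $n_i\in\ZX$. If $\sum_ig_ie^{\psi_i}=0$, then $\sum_{n_i=n}g_ie^{\psi_i}=0$ for every $n$.\end{lem}

\begin{proof} It suffices to show that $S=\sum_in_ig_ie^{\psi_i}$ vanishes, since one can then iterate and use a Vandermonde determinant. We may assume $g_i\in\CX[[t]]$. Suppose that $S=st^\nu+\cdots$ with $s\neq0$, and enlarge $R$ so that $s$ and $\gamma$ are units.

Let $p$ be a large prime, so that $R/pR\neq0$. We compute modulo $t^{bp+\nu+1}$. Since $b<N$, the $g_i$ then have coefficients in $R\otimes\ZX_{(p)}$. Only the terms $\psi_i^j/j!$ with $j<2p$ contribute to $e^{\psi_i}$. By Wilson's theorem, $p/(p+j)!\equiv-1/j!\pmod p$ for $0\leq j<p$. Moreover $\psi_i^p\equiv n_i\gamma^pt^{bp}$ modulo $(p,t^{(b+1)p})$. Therefore
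\[0=p\sum_ig_ie^{\psi_i}\equiv-\gamma^ps\,t^{bp+\nu}\pmod{p,\ t^{bp+\nu+1}},\]
a contradiction.\end{proof}

\subsection{Deformation of a Common Solution}\label{deform}

From now on, $y\in\calD$ is $\sigma$-algebraic over $\CX(x)$ and we assume that $y\notin k$. Let $\theta=x\der$. For some $n$, the vector $z=(y,\theta y,\ldots,\theta^{n-1}y)$ and its first coordinate satisfy
\begin{equation}\label{system}\theta z=\Phi(z),\qquad P(y,\sigma y,\ldots,\sigma^my)=0 .\end{equation}
Here $\Phi=(z_2,\ldots,z_n,\Phi_n)$ is rational over $\CX(x)$ and defined at $z$. The polynomial $P$ is irreducible over $\CX(x)$, and $m\geq1$ is minimal. We write $P_j(y)$ for its partial derivative with respect to the variable $\sigma^jy$. Since $P$ generates the ideal of relations and involves both extreme variables, $P_0(y)\neq0$ and $P_m(y)\neq0$.

The linearization of (\ref{system}) along a solution $Z$ with first coordinate $Y$ is
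\begin{equation}\label{lin}\theta\eta=\Phi'(Z)\eta,\qquad\sum_jP_j(Y)\,\sigma^j\delta=0,\end{equation}
where $\delta$ is the first coordinate of $\eta$. The first equation implies $\eta=(\delta,\theta\delta,\ldots,\theta^{n-1}\delta)$.

By the formal classification (\cite{PS}, Ch.~3), we can choose $t=x^{-1/N}$ so that $z\in\CX((t))^n$ and $\theta\eta=\Phi'(z)\eta$ is equivalent over $\CX((t))$ to a block diagonal system with blocks $\theta Q_i+C_i$. The $C_i$ are constant matrices. The $Q_1,\ldots,Q_l\in t^{-1}\CX[t^{-1}]$ are distinct, and we call them the {\em exponents}. Degrees are taken with respect to $x$.

Let $\calB=\calP[x^\alpha\ (\alpha\in\CX),\log x]$. This is a domain on which $\theta$ is surjective, and its fraction field has constants $\CX$. Every regular singular system over $\calP$ has a fundamental matrix over $\calB$. Each finite subset of $\calB$ lies in a finitely generated $\theta$-stable $\CX[[t]]$-module, on which $\sigma=\exp(\der)$ converges. If $\deg Q<1$, then $\sigma$ acts on $e^Q\calB$ by $\sigma e^Q=\exp(\sigma Q-Q)e^Q$.

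\begin{prop}\label{defprop} There are a solution $Z_c\in\calB[[c]]^n$ of (\ref{system}) with $Z_0=z$, and an integer $K\geq1$, with the following property. Let $Q$ be an exponent with $0<\deg Q<1$. If $\eta\in e^Q\calB[[c]]^n$ satisfies (\ref{lin}) along $Z_c$ modulo $c^K$, then $\eta$ vanishes at $c=0$.\end{prop}

Here $\theta c=0$ and $\sigma c=c$. The deformation is needed because $z$ itself may not be tame.

\begin{proof} {\em 1. A family with bounded denominators.} Let $T$ be a sufficiently accurate Laurent polynomial approximation to the gauge transformation above. Choose $M$ large, and then a sufficiently long truncation $z^*$ of $z$. The substitution $z=z^*+t^MT\zeta$ turns the first equation of (\ref{system}) into
\begin{equation}\label{normal}\theta\zeta=\Lambda\zeta+tG(t,\zeta),\qquad G\in R[[t,\zeta]]^n .\end{equation}
Here $\Lambda$ has blocks $\theta Q_i+C_i$, with $C_i$ changed by a scalar. Our solution becomes a vector $\bar\zeta\in t\CX[[t]]^n$.

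Write $\zeta=(u,v)$, where $u$ corresponds to the exponent $0$ and is empty if there is no such exponent. The matrix $\Lambda_u$ is constant, while $\Lambda_v^{-1}$ has entries in $tR[[t]]$. For a vector $h$ over $tR[[t,u]]$, let $\theta_h$ be the continuous derivation of $\calO=\CX[[t,u]]$ with $\theta_ht=-t/N$ and $\theta_hu=\Lambda_uu+tG_u(t,u,h)$. The map
\[h\mapsto\Lambda_v^{-1}\bigl(\theta_hh-tG_v(t,u,h)\bigr)\]
is a $t$-adic contraction. Let $h$ be its fixed point and write $\theta$ for $\theta_h$. Then $(u,h)$ solves (\ref{normal}) in $\calO$. We denote the corresponding solution of $\theta Z=\Phi(Z)$ by $Z\in R[[t,u]][1/t]^n$, and its first coordinate by $Y$.

The difference $\epsilon=\bar v-h(t,\bar u)$ satisfies $\theta\epsilon=(\Lambda_v+O(t))\epsilon$. Comparing orders in $t$ gives $\epsilon=0$. So evaluation at $\bar u$ commutes with $\theta$ and sends $Z$ to $z$.

On $\calO[1/t]$ we put $\der=t^N\theta$ and $\sigma=\exp(\der)$. Both operators preserve tameness and commute with evaluation at $\bar u$. Let $\pp$ be the set of tame elements that vanish at $\bar u$. Then $\theta\pp\subset\pp$ and $P(Y,\ldots,\sigma^mY)\in\pp$.

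{\em 2. A determinant.} Fix an exponent $Q$ with $0<\deg Q<1$, whose block has size $e$. Write $\eta=t^MT(\eta_1,\eta_2)$, with $\eta_1$ corresponding to $Q$. In these coordinates, the first equation of (\ref{lin}) along $Z$ has matrix ${\rm diag}(\Lambda_1,\Lambda_2)+t(B_{ij})$, with $B_{ij}$ over $R[[t,u]]$. The inverse of the operator $X\mapsto\Lambda_2X-X\Lambda_1$ has entries in $tR[[t]]$. So, again by contraction, the equation
\[\theta X=\Lambda_2X-X\Lambda_1+t(B_{21}+B_{22}X-XB_{11}-XB_{12}X)\]
has a solution over $tR[[t,u]]$. The vector $\eta_3=\eta_2-X\eta_1$ then satisfies
\begin{equation}\label{rest}\theta\eta_3=(\Lambda_2+tB_{22}-tXB_{12})\eta_3 .\end{equation}

If $\eta_3=0$ and $\eta_1=e^Q\xi$, the system reduces to $\theta\xi=S\xi$ with $S$ over $R[[t,u]]$. Furthermore $\delta=e^Qr\xi$ for a row vector $r$ over $R[[t,u]][1/t]$. For row vectors put $\nabla r=\theta r+rS$, so that $\theta(r\xi)=(\nabla r)\xi$. Then $\sigma^j(r\xi)=(\exp(jt^N\nabla)r)\xi$, and the row in parentheses is tame. The second equation of (\ref{lin}) becomes
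\[\ell\xi=0,\qquad\ell=\sum_{j=0}^me^{\varphi_j}\ell_j,\qquad\varphi_j=\sigma^jQ-Q,\]
with tame rows $\ell_j$. We have $\varphi_j=j\gamma t^b+O(t^{b+1})\in R[[t]]$, where $\gamma\neq0$ and $b=N(1-\deg Q)$. Define
\[f_Q=\det(\ell,\nabla\ell,\ldots,\nabla^{e-1}\ell)=\sum_{\kappa_0+\cdots+\kappa_m=e}f_\kappa\exp\Bigl(\sum_j\kappa_j\varphi_j\Bigr)\ \in\calO[1/t].\]
The $f_\kappa$ are tame. Only $\kappa=(0,\ldots,0,e)$ has weight $\sum j\kappa_j=me$, and we call its coefficient $f_Q^*$.

We claim that $f_Q^*(\bar u)\neq0$. Let $\Xi$ be a fundamental matrix over $\calB$ of $\theta\xi=S(\bar u)\xi$. Its columns give $e$ independent solutions $\eta$, whose first coordinates $\delta_i$ are linearly independent over $\CX$. The product $f_Q^*(\bar u)\exp(e\varphi_m)\det\Xi$ is the Wronskian, with respect to $\theta$, of the elements $e^{-Q}P_m(y)\sigma^m\delta_i$. It is therefore nonzero.

Lemma~\ref{exps} now yields the following.
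\begin{quote}$(*)$\ \ If $a$ is a tame vector sufficiently close to $\bar u$ in the $t$-adic topology, then $f_Q(a)\neq0$.\end{quote}

{\em 3. The zero set of $\pp$.} Choose $g=(g_1,\ldots,g_s)$ in $\pp\cap\calO$ whose gradients at $\bar u$, with respect to $u$, form a basis of the $\CX((t))$-span of the gradients of $\pp$ at $\bar u$. Write $u=(u',u'')$ so that $J=\det(\der g/\der u')$ has finite order $\nu$ at $\bar u$. Let $w$ be new variables and let $M'$ be large. By Hensel's lemma there is a unique vector $U=(U',U'')$ over $\CX[[t,w]]$ with
\[U''=\bar u''+t^{M'}w,\qquad U'\equiv\bar u'\pmod{t^{M'-\nu}},\qquad g(U)=0 .\]
It reduces to $\bar u$ at $w=0$. Let $\rho:\calO[1/t]\to\CX[[t,w]][1/t]\subset\CX((t))[[w]]$ be the substitution $u\mapsto U$.

We have $\rho(\pp)=0$. Indeed, Cramer's rule gives derivations $D_i=J\der/\der u_i''+\sum_jd_{ij}\der/\der u_j'$, with tame coefficients, that annihilate $g$. By the choice of $g$, they map $\pp$ to $\pp$. Also $\rho(D_if)=t^{-M'}\rho(J)\,\der\rho(f)/\der w_i$. If $\rho(\pp)$ had a nonzero element, one of least order in $w$ would have positive order, and some $D_i$ would lower that order.

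We also have $\rho(f_Q)\neq0$ for every $Q$ under consideration. To see this, give $w$ a value over $t\CX[[t]]$ for which $U''$ becomes a polynomial $a''$, and let $a=(a',a'')$ be the resulting value of $U$. Write $a'=a^*+t^{\nu+1}v'$, where $a^*$ is the truncation of $a'$ modulo $t^{2\nu+2}$. By Taylor's formula, $g(a',a'')=0$ takes the form $v'=t\Psi(t,v')$ for a tame power series $\Psi$. Iteration shows that $v'$, and hence $a$, is tame. As $M'$ is large, $(*)$ gives $f_Q(a)\neq0$.

{\em 4. The deformation.} Extend $\theta$ to $\CX((t))[[w]]$ by requiring $\theta\rho(u'')=\rho(\theta u'')$. Since $\rho$ kills $g$ and $\theta g$, and $\rho(J)$ is invertible, the chain rule gives $\theta\rho=\rho\theta$. The series $\theta w$ have no constant term in $w$. Their linear part defines a subsystem of the linearization at $\bar u$ of the equation for $u$. The latter has no pole at $t=0$, so this subsystem is regular singular.

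Let $W$ be a fundamental matrix of the subsystem over $\calB$. Variation of constants yields a formal solution $w=W{\bf c}+O({\bf c}^2)$ over $\calB[[{\bf c}]]$, where ${\bf c}$ is a tuple of parameters. Substitution of this solution is injective. Restricting ${\bf c}$ to a general line and composing with $\rho$, we get a differential homomorphism $\iota:\calO[1/t]\to\calB[[c]]$ which kills $\pp$ and none of the $f_Q$.

At $c=0$ the map $\iota$ is evaluation at $\bar u$. Each of its coefficients in $c$ is $t$-adically continuous, so $\iota$ commutes with $\sigma$. Thus $Z_c=\iota(Z)$ solves (\ref{system}). Let $K\geq 1$ exceed the orders in $c$ of all the $\iota(f_Q)$.

Finally, let $\eta$ be as in the statement, and compute modulo $c^K$. If $\eta_3\neq0$, its lowest coefficient in $c$ is $e^Q\epsilon$, where by (\ref{rest})
\[\theta\epsilon=(\Lambda_2-\theta Q+O(t))\epsilon .\]
The matrix $(\Lambda_2-\theta Q)^{-1}$ is divisible by $t$, and the entries of $\epsilon$ lie in a finitely generated $\theta$-stable $\CX[[t]]$-module. This forces $\epsilon=0$. So $\eta_3=0$. By Step 2, $\xi$ is annihilated by all the rows $\iota(\nabla^i\ell)$. Hence $\iota(f_Q)\xi\equiv0\pmod{c^K}$, and $\xi$ vanishes at $c=0$.\end{proof}

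\subsection{The Stokes Phenomenon}\label{stokes}

Write $P_j(y)=\beta_jx^d+\mbox{(lower terms)}$, where $d$ is the largest degree that occurs, and let $\chi(X)=\sum_j\beta_jX^j\neq0$. Automorphisms of $\CX$ act on $\calP$ coefficientwise. They commute with $\sigma$ and $\der$ and preserve $k$.

\begin{lem}\label{lindemann} After applying an automorphism of $\CX$, we may assume that $\chi(e^\lambda)\neq0$ whenever $\lambda x$ is the leading term of an exponent.\end{lem}

\begin{proof} Consider the $\overline\QX$-algebra generated by these $\lambda$, the nonzero $\beta_j$, and their inverses. Let $V$ be its spectrum. By the Hermite--Lindemann theorem, the continuous functions $\sum_j\beta_je^{j\lambda}$ on $V(\CX)$ vanish at no algebraic point. They are therefore simultaneously nonzero on a nonempty open set. By Baire's theorem, this set contains a point that is generic over $\overline\QX$. Such a point is an embedding of our algebra in $\CX$, and it extends to an automorphism of $\CX$.\end{proof}

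We shall use two analytic facts. For a ray on the Riemann surface of $\log x$, consider germs of holomorphic functions on sectors at infinity around the ray. Let $\calA$ be the ring generated by $\log x$, the $x^\alpha$, and the germs having an asymptotic expansion in $\calP$. Expansion is a homomorphism $\calA\to\calB$ commuting with $\theta$ and $\sigma$.

\begin{enumerate}
\item[(S1)] Every $f\in\calD$ is multisummable \cite{braaksma}. For each ray, the two lateral summations $s^\pm:\calD\to\calA$ are homomorphisms of differential algebras. They extend the summation of convergent series, and $s^\pm f$ has expansion $f$. If $s^+f=s^-f$ for all rays, then $f$ converges \cite{balser}.
\item[(S2)] Let $A$ be a matrix of germs with expansions in $\calP$. The solution space of $\theta\eta=A\eta$ is a direct sum of spaces $V_Q\subset e^Q\calA^n$, indexed by the exponents of the formal system. Expansion maps $V_Q$ isomorphically onto the space of formal solutions in $e^Q\calB^n$ (\cite{wasow}, Theorem 19.1).
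\end{enumerate}

The maps $s^\pm$ commute with $\sigma$. Indeed, after ramification, a multisummable series is a finite sum of series each of which is summable of a single level \cite{balser}. For these the assertion follows from Watson's uniqueness theorem, because $\sigma$ is a holomorphic change of the variable $t$ tangent to the identity.

It follows from (S2) that, for $g\in e^Q\calA^n$, the equation $\theta\eta=A\eta+g$ has a solution in $e^Q\calA^n$. One applies (S2) to the homogeneous system obtained by adjoining the functions $e^Qx^\alpha(\log x)^j$ needed to express $g$ as new unknowns.

\begin{proof}[Proof of Proposition~\ref{base}] Suppose that $y\notin k$. We normalize as in Lemma~\ref{lindemann} and take $Z_c$ and $K$ from Proposition~\ref{defprop}. By Lemma~\ref{convergent}, $y$ diverges. So $s^+y\neq s^-y$ for some ray. We compute modulo $c^{lK}$, where $l$ is the number of exponents.

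Each coefficient of $Z_c$ after the first satisfies a linear differential equation over the field generated by the earlier ones, so it is differentially algebraic. Write these coefficients in the $\calP$-basis $x^\alpha(\log x)^j$ of $\calB$, with $\alpha$ in a $\QX$-linear complement of $\QX$ in $\CX$. Their components lie in $\calD$. To see this, separate the components using the differential automorphisms of $\calB$ that multiply $x^\alpha$ by a character and add a constant to $\log x$.

We can therefore apply $s^\pm$ to the components and obtain solutions $Z^\pm$ of (\ref{system}) with coefficients in $\calA$. Let $\eta=Z^+-Z^-=\sum_j\eta_jc^j$, with first coordinate $\delta$. Each $\eta_j$ has expansion $0$, and $\eta_0\neq0$. Subtracting the equations for $Z^+$ and $Z^-$ gives
\begin{equation}\label{exact}\theta\eta=A\eta,\qquad\sum_jb_j\,\sigma^j\delta=0,\end{equation}
where $A$ and the $b_j$ have coefficients in $\calA$. Their expansions are the coefficients of (\ref{lin}) along $Z_c$.

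We move the ray slightly so that the leading terms of the nonzero elements among $Q_i$, $Q_i-Q_j$, and the $\der Q_i$ of positive degree have nonzero real part on it. Number the exponents so that $e^{Q_i-Q_{i+1}}$ decays. Put $\calA_0=0$ and $\calA_i=e^{Q_i}\calA^n$. Then $\calA_{i-1}\subset\calA_i$, and the elements of $\calA_{i-1}$ have expansion $0$ in $e^{Q_i}\calB^n$.

Let $i(j)$ be the least $i$ such that $\eta_0,\ldots,\eta_j\in\calA_i$, and put $i(-1)=0$. This is well defined by induction. Indeed, by (\ref{exact}) and (S2), $\eta_j$ is the sum of an element of $\calA_{i(j-1)}$ and of elements of the spaces $V_{Q_i}$ attached to $A|_{c=0}$. The same decomposition shows that if $i=i(j)>i(j-1)$, then $\eta_j$ has nonzero expansion in $e^{Q_i}\calB^n$. In that case $e^{Q_i}$ decays, since $\eta_j$ has expansion $0$ in $\calB^n$.

We claim that $Q=Q_{i(0)}$ has degree less than $1$. At $c=0$ we have $\delta=e^Qg$, where $g$ has a nonzero expansion $\hat g$, and
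\[\sum_jb_j\,e^{\sigma^jQ-Q}\,\sigma^jg=0 .\]
If $\deg Q>1$, the exponential with $j=0$ or the one with $j=m$ exceeds all the others by more than any power of $x$. Dividing by it and expanding gives $P_0(y)\hat g=0$ or $P_m(y)\sigma^m\hat g=0$, which is false. If $Q$ has leading term $\lambda x$, then $e^{\sigma^jQ-Q}=e^{j\lambda}(1+O(t))$. Take a basis element $x^\alpha(\log x)^\nu$ occurring in $\hat g$ with $\nu$ maximal. The leading term of its coefficient in the expanded equation gives $\chi(e^\lambda)=0$, contrary to Lemma~\ref{lindemann}. This proves the claim.

Each $e^{Q_{i(j)}}$ decays, and does so no faster than $e^{Q_{i(0)}}$. Hence $0<\deg Q_{i(j)}<1$ for all $j$. The nondecreasing sequence $i(0),\ldots,i(lK-1)$ takes some value $i$ at least $K$ times. Let $j$ be the first index at which it does so. Expand $\eta$ modulo $c^{j+K}$ in $e^{Q_i}\calB[[c]]^n$ and divide by $c^j$. By (\ref{exact}), the result solves (\ref{lin}) along $Z_c$ modulo $c^K$, and it is nonzero at $c=0$. This contradicts Proposition~\ref{defprop}.\end{proof}

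\end{document}
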